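\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,hmargin=28mm,top=26mm,bottom=28mm,includeheadfoot]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\V}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
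\newcommand{\MM}{\mathbb M}
\newcommand{\SB}{\mathbf B}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Proj}{Proj}

\title[Log canonical boundaries and singular K\"ahler fibers]
{Invariance of plurigenera for log canonical boundaries and singular
K\"ahler fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the logarithmic plurigenera are constant in a smooth
family of compact K\"ahler manifolds with a relative simple normal
crossing boundary, for all real boundary coefficients in the closed
interval $[0,1]$. The total space need not be K\"ahler, and the
statement is false for every coefficient greater than one. We also
prove the invariance of plurigenera for flat families whose central
fiber is a compact K\"ahler space with canonical singularities, and
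for central fibers in Fujiki's class which have canonical
singularities and map bimeromorphically onto such a space. The proofs
combine recent preprints on the K\"ahler minimal model program and
abundance with a Hodge-theoretic extension criterion for log canonical
pairs.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact complex manifold, and let $B=\sum_ib_iD_i$ be an
effective real divisor with simple normal crossing (SNC) support. The
logarithmic plurigenera
\[
 P_m(X,B)=h^0\bigl(X,mK_X+\lfloor mB\rfloor\bigr),\qquad m\ge1,
\]
count the $m$-canonical forms with a pole of order at most $mb_i$
along $D_i$. When every $b_i$ equals one, they are Iitaka's invariants
of the open manifold $X\setminus B$. By upper semicontinuity, $P_m$
can vary in a family only if some form on a special fiber fails to
extend. We show that this does not happen for K\"ahler fibers as long
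as $b_i\le1$.

For projective families with $B=0$ the invariance is Siu's theorem
\cite{Siu}. Kawamata \cite{Kaw} and Takayama \cite{Tak} allowed fibers
with canonical singularities. Hacon--McKernan--Xu proved the log smooth
projective case for $b_i<1$ \cite[Theorem~4.2]{HMX}, and for $b_i\le1$
when one fiber has a good minimal model
\cite[Theorem~1.2 and Corollary~1.4]{HMX}.

The K\"ahler problem goes back to Levine \cite{Lev} and Siu \cite{Siu};
infinitesimal results are due to Cao--P\u{a}un \cite{CP}. For a
K\"ahler total space it was solved by Li--P\u{a}un--Wang--Zhou
\cite{LPWZ} when $B=0$, and by Liu--Wan \cite[Theorem~1.1]{LW} when
$b_i<1$. Using the K\"ahler abundance theorem of \cite{OAI}, Li--Rao
\cite{LR} for $B=0$ and Hu--Liu \cite[Theorem~1.1]{HL1} for $b_i<1$
then showed that only the fibers need be K\"ahler; see also \cite{HL3}
for jump loci. The theorems just cited concern smooth fibers and
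exclude the coefficient one. For that coefficient,
\cite[Section~8.4]{LW} extends only the sections which vanish along the
reduced boundary, or assumes the vanishing of a cohomology group.

Let $\Delta$ be a disk about $0$ with coordinate $t$, and let
$p\colon\X\to\Delta$ be a proper holomorphic submersion with connected
fibers $X_t$. A divisor $\cB=\sum_ib_i\cD_i$ on $\X$ is \emph{relative
SNC} if its support is an SNC divisor all of whose strata are smooth
over $\Delta$. We write $B_t=\cB|_{X_t}$. Our first result covers the
whole log canonical range.

\begin{theorem}\label{thm:main}
Let $p\colon\X\to\Delta$ and $\cB$ be as above, with real coefficients
$0\le b_i\le1$, and assume that $X_0$ is K\"ahler. Then, for each
$m\ge1$, every section of $mK_{X_0}+\lfloor mB_0\rfloor$ extends to a
section of $mK_{\X/\Delta}+\lfloor m\cB\rfloor$ on a neighborhood of
$X_0$. In particular, $P_m(X_t,B_t)$ is constant near $t=0$.
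\end{theorem}

The bound $b_i\le1$ is optimal: for every $b>1$ the conclusion fails
for a projective family of ruled surfaces with a boundary coefficient
equal to $b$ (Example~\ref{ex:sharp}). Local freeness and base change
over bases of any dimension are given in Theorem~\ref{thm:base}. The
case of a reduced boundary reads as follows.

\begin{corollary}\label{cor:open}
If every fiber $X_t$ is K\"ahler and $\cB$ is a reduced relative SNC
divisor, then the logarithmic plurigenera and the logarithmic Kodaira
dimension of $X_t\setminus B_t$, computed on the compactification
$X_t$, are independent of $t$.
\end{corollary}

Our second result removes the smoothness of the family. For a
$\Q$-line bundle $D$ we denote by $\SB(D)$ its stable base locus. For a
prime divisor $F$ on a bimeromorphic model of $X$ we denote by
$a(F;X,B)$ its discrepancy; if $F$ lies on $X$, this is minus its
coefficient in $B$. We consider the following condition on a pair
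$(X,B)$:
\begin{equation}\label{eq:star}
 a(F;X,B)\ge0\quad\text{whenever the center of $F$ lies in }
 \SB(K_X+B).
 \tag{$*$}
\end{equation}

\begin{theorem}\label{thm:singular}
Let $p\colon\X\to\Delta$ be proper and flat, with $\X$ normal and with
normal connected K\"ahler central fiber $X_0$. Let $\cB$ be an
effective $\Q$-divisor whose support does not contain $X_0$, such that
$K_\X+\cB$ is $\Q$-Cartier. Suppose that $(X_0,B_0)$ is klt and
satisfies \eqref{eq:star}. Then, whenever $m\cB$ is integral, every
section of $\OO_{X_0}(m(K_{X_0}+B_0))$ extends to a section of
$\OO_\X(m(K_\X+\cB))$ on a neighborhood of $X_0$.
\end{theorem}

We assume neither $\Q$-factoriality nor any positivity. The theorem
removes the hypotheses of projectivity and bigness from the extension
theorems of Koll\'ar \cite{Kol} and Feng--Li--Rao
\cite[Theorem~1.6]{FLR}. Some condition such as \eqref{eq:star} is
needed when the boundary degenerates \cite{dFH}. It holds automatically
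if $B=0$ and the singularities are canonical. We thus obtain the
K\"ahler form of the theorem of Kawamata and Takayama, together with a
class of non-K\"ahler fibers.

\begin{corollary}\label{cor:canonical}
Let $p\colon\X\to\Delta$ be proper and flat, and let $X_0$ be
irreducible with canonical singularities. Suppose that $X_0$ is
K\"ahler, or more generally that it has a bimeromorphic morphism onto a
compact K\"ahler space with canonical singularities. Then, for each
$m\ge1$, the plurigenus $P_m(X_t)$ is constant near $t=0$.
\end{corollary}

This applies, for example, to every small resolution, K\"ahler or not,
of a compact K\"ahler threefold with nodes.

Like the theorems of \cite{HL1,LR}, these results rest on recent
preprints. They are the K\"ahler minimal model program (MMP) of
Hacon--Xie \cite{HX}, and the good divisorial Zariski decomposition of
\cite[Theorem~2.13]{OAI} with its consequences in \cite{HL2}. The
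decomposition in turn uses logarithmic Iitaka subadditivity, for which
see the references in \cite{HL2,LR}. We state exactly what we use in
Section~\ref{sec:inputs}. The results of
Sections~\ref{sec:criterion} and~\ref{sec:relative} do not depend on
these preprints.

One expects the same conclusions for an arbitrary central fiber in
Fujiki's class $\mathscr C$; compare the discussion of Moishezon fibers
in \cite{Kol}. We do not prove this; see Remark~\ref{rem:fujiki}. Nor
do we treat the semipositive twists of \cite[Theorem~7.1]{LW}.

\subsection*{Strategy of the proof}
The $L^2$ methods used in \cite{LW,HL1} require an integrable boundary
weight, and this fails at the coefficient one. In
Section~\ref{sec:criterion} we replace them by a criterion which needs
only log canonicity. The roots of a pluricanonical form define a local
system on a Zariski open subset of the central fiber. The obstruction
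to lifting a section dies in the cohomology of this local system for a
topological reason, and logarithmic Hodge theory shows that it was
already zero. This develops the argument of Levine \cite{Lev} and
Koll\'ar--Mori \cite[12.5.5]{KM92}, and uses the injectivity method of
Esnault--Viehweg \cite{EV}.

The criterion applies once most of the base locus has been removed by
the MMP. In Section~\ref{sec:relative} we extend steps of the MMP from
the central fiber to the family. The method is Koll\'ar's \cite{Kol},
as developed in \cite{HLR}, \cite[Theorem~7.7]{HX} and
\cite[Proposition~2.2]{HL1}. A pair with reduced boundary cannot in
general be made canonical by blowing up. We therefore work with
\eqref{eq:star} in place of canonicity, and we carry a second, klt
boundary along the steps.

In Section~\ref{sec:central} we construct the steps on the central
fiber. On a singular fiber we cannot pass to a $\Q$-factorialization,
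since it need not deform. We use ample models instead, and stop at a
small positive scaling number, where the criterion already applies. In
Section~\ref{sec:proof} we arrange \eqref{eq:star} for a log smooth
pair by blowing up strata according to the Newton polyhedra of the
given section, and we complete the proofs. Applications and the example
are in Section~\ref{sec:applications}.

\section{A Hodge-theoretic criterion for extension}
\label{sec:criterion}

In this section we prove Theorem~\ref{thm:criterion}, which extends
sections from a log canonical central fiber in class $\mathscr C$, that
is, one bimeromorphic to a compact K\"ahler manifold.

\subsection{Conventions}

We follow \cite{KM98} for singularities of pairs and \cite{Fuj} for
their analytic theory. The relative Kawamata--Viehweg theorem holds for
projective morphisms of analytic spaces \cite[Section~5]{Fuj}. We use
three of its standard consequences: inversion of adjunction for plt
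pairs, the normality of the reduced boundary of a plt pair
\cite[Theorem~5.50 and Proposition~5.51]{KM98}, and the fact that
$\OO(G)$ is Cohen--Macaulay for an integral $\Q$-Cartier divisor $G$ on
a klt pair \cite[Corollary~5.25]{KM98}.

By a \emph{family} we mean a proper surjective map $\V\to\Delta$ from a
normal irreducible complex space, whose scheme-theoretic central fiber
$V=\{t=0\}$ is normal and connected, of dimension $n\ge1$. The map is
flat, and it is a submersion along $V_{\rm reg}$. We shrink $\Delta$
without comment, and we identify $K_\V$ with $K_{\V/\Delta}$ by means
of $dt$.

A \emph{boundary} on a family is an effective $\Q$-divisor $\cB$ such
that $V\not\subset\Supp\cB$ and $\cD=K_\V+\cB$ is $\Q$-Cartier. Let $B$
be the closure of $\cB|_{V_{\rm reg}}$. Then $\cD|_V=D:=K_V+B$. If
$m\cB$ is integral, $\OO_\V(m\cD)$ denotes the reflexive sheaf of
$m$-canonical forms with poles bounded by $m\cB$, and likewise on $V$.
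For a nonzero section $s$ of $\OO_V(mD)$, we write $\Div(s)$ for its
divisor of zeros as a section of this sheaf. It is effective, integral
and $\Q$-Cartier. We say that $s$ \emph{extends} if it is the
restriction of a section of $\OO_\V(m\cD)$ defined near $V$.

We call a boundary $\cC$ \emph{klt} if $(V,C)$ is klt, or equivalently
if $(\V,V+\cC)$ is plt. If $\V$ carries a klt boundary, then for every
boundary $\cB$ and every $m$ with $m\cB$ integral we have
\begin{equation}\label{eq:restriction}
 \OO_\V(m\cD)/t\,\OO_\V(m\cD)=\OO_V(mD).
\end{equation}
Indeed, the left side is Cohen--Macaulay, hence reflexive on $V$, and
the two sides agree on $V_{\rm reg}$. Equality \eqref{eq:restriction}
also holds whenever $m\cD$ is Cartier.

\begin{theorem}\label{thm:criterion}
Let $\cB$ be a boundary on a family $\Y\to\Delta$ whose central fiber
$Y$ is in class $\mathscr C$. Let $1\le m\le q$ and $q\ge2$. Assume
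that $m\cB$ and $q\cB$ are integral and that \eqref{eq:restriction}
holds in degrees $m$ and $q$. Suppose that there is a nonzero section
$\tau$ of $\OO_Y(qD)$ such that
\[
 \Bigl(Y,\;B+\frac{q-1}{q}\Div(\tau)\Bigr)
\]
is log canonical. Then every section of $\OO_Y(mD)$ extends.
\end{theorem}

\subsection{The local system of roots}

For $k\in\{m,q\}$ put
\[
 \Theta_k=B+\frac{k-1}{q}\Div(\tau),\qquad
 U_k=Y_{\rm reg}\setminus\Supp\Theta_k .
\]
The pair $(Y,\Theta_k)$ is log canonical, and $U_k=U_q$ unless $k=1$.
On $U_q$ the form $\tau$ has neither zeros nor poles. Its local $q$-th
roots $\sigma$ are nowhere vanishing $n$-forms, and they span a rank
one local system $\LL\subset\Omega^n_{U_q}$ with finite monodromy. Put
$\MM_k=\LL^{\otimes(k-1)}$ for $k\ge2$, and let $\MM_1$ be the constant
sheaf $\CC$ on $U_1$. Then
\begin{equation}\label{eq:roots}
 \OO_Y(kD)|_{U_k}\simeq\Omega^n_{U_k}\otimes_\CC\MM_k,
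 \qquad s\longmapsto\frac{s}{\sigma^{k-1}}\otimes\sigma^{k-1}.
\end{equation}
For a local system $\MM$ on an open set $U\subset Y_{\rm reg}$, the
inclusion of the top term into the holomorphic de Rham complex gives a
map
\[
 \theta\colon H^1(U,\Omega_U^n\otimes\MM)\longrightarrow H^{n+1}(U,\MM).
\]

\begin{lemma}\label{lem:injective}
Restriction to $U_k$ followed by $\theta$ is an injection
\[
 H^1(Y,\OO_Y(kD))\longrightarrow H^{n+1}(U_k,\MM_k).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Logarithmic Hodge theory.}
Choose a modification $\nu\colon W\to Y$ from a compact K\"ahler
manifold, and an analytic set $A\subset Y$ which is the union of
$\Supp\Theta_k$ and a set of codimension at least two, such that $\nu$
is an isomorphism over $U=Y\setminus A\subset U_k$ and
$\Sigma=\nu^{-1}(A)$ is an SNC divisor. It suffices to prove
injectivity after restricting further to $U$.

Let $\mathcal L$ be Deligne's extension of $\OO_U\otimes\MM_k$ to $W$
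with residues in $[0,1)$, and put
$\mathcal K=\Omega^n_W(\log\Sigma)\otimes\mathcal L$. The complex
$\Omega_W^\bullet(\log\Sigma)\otimes\mathcal L$ computes
$H^\bullet(U,\MM_k)$ \cite{Del}. Its Hodge spectral sequence
degenerates at $E_1$, because $W$ is compact K\"ahler and $\MM_k$ is
unitary \cite{Tim}; compare \cite[Theorem~3.2]{EV}. Hence
$H^1(W,\mathcal K)\to H^{n+1}(U,\MM_k)$ is injective. The Leray
spectral sequence gives an injection
$H^1(Y,\nu_*\mathcal K)\to H^1(W,\mathcal K)$, and both maps are
compatible with restriction to $U$. It remains to show that
\eqref{eq:roots} extends to an isomorphism
$\OO_Y(kD)\simeq\nu_*\mathcal K$.

\medskip\noindent
\emph{Step 2: Orders along $\Sigma$.}
A local generator of $\mathcal L$ is $\prod_iz_i^{\alpha_i}$ times a
flat multivalued section, where the $z_i$ define the components of
$\Sigma$ and $0\le\alpha_i<1$. Thus a meromorphic $k$-canonical form
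$s$, holomorphic on $U$, is a section of $\mathcal K$ exactly when the
multivalued $n$-form $\nu^*s/\sigma^{k-1}$ has order at least $-1$
along each component $F$ of $\Sigma$. Let $G$ be the divisor of $s$ as
a meromorphic section of $\OO_Y(kD)$. Then
\[
 \ord_F\nu^*s=\mult_F\nu^*G+k\,a(F;Y,B).
\]
The same formula holds for $\tau$, with $q$ in place of $k$. Therefore
\begin{equation}\label{eq:order}
 \ord_F\bigl(\nu^*s/\sigma^{k-1}\bigr)=\mult_F\nu^*G+a(F;Y,\Theta_k).
\end{equation}
If $G\ge0$, the right side is at least $-1$ by log canonicity.

Conversely, suppose that \eqref{eq:order} is at least $-1$ for every
$F$. A component $F$ of $\Sigma$ which is not exceptional is a
component of $\Theta_k$, so that $a(F;Y,\Theta_k)<0$. The integer
$\mult_FG$ is then greater than $-1$, hence nonnegative. Thus $G\ge0$.
\end{proof}

For an open set $U\subset Y_{\rm reg}$ and $j\ge1$, let
$\Omega_j^\bullet$ be the restriction to $U$ of
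$\Omega^\bullet_{\Y/\Delta}/t^j\Omega^\bullet_{\Y/\Delta}$. For a local
system $\MM$ on $U$ we have an exact sequence of complexes
\begin{equation}\label{eq:derham}
 0\longrightarrow\Omega_U^\bullet\otimes\MM
 \xrightarrow{\ t^j\ }\Omega^\bullet_{j+1}\otimes\MM
 \longrightarrow\Omega^\bullet_j\otimes\MM\longrightarrow0 .
\end{equation}
Let
$\delta\colon H^0(U,\Omega_j^n\otimes\MM)\to H^1(U,\Omega^n_U\otimes\MM)$
be the connecting map of its part of degree $n$.

\begin{lemma}\label{lem:topological}
We have $\theta\circ\delta=0$.
\end{lemma}

\begin{proof}
By the relative Poincar\'e lemma, $\Omega_j^\bullet$ is a resolution of
the constant sheaf $\CC[t]/(t^j)$. Hence \eqref{eq:derham} is
quasi-isomorphic to
\[
 0\longrightarrow\MM\longrightarrow\MM\otimes\CC[t]/(t^{j+1})
 \longrightarrow\MM\otimes\CC[t]/(t^j)\longrightarrow0 .
\]
This sequence splits, so the connecting maps of \eqref{eq:derham} in
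hypercohomology vanish. The part of degree $n$ is a subsequence of
\eqref{eq:derham}, and the assertion follows from the naturality of
connecting maps.
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
For $k\in\{m,q\}$ put $\cF^k=\OO_\Y(k\cD)$ and
$\cF^k_j=\cF^k/t^j\cF^k$. By \eqref{eq:restriction} we have exact
sequences
\begin{equation}\label{eq:jets}
 0\longrightarrow\OO_Y(kD)\xrightarrow{\ t^j\ }\cF^k_{j+1}
 \longrightarrow\cF^k_j\longrightarrow0 .
\end{equation}
The obstruction to lifting a section of $\cF^k_j$ by one order
therefore lies in $H^1(Y,\OO_Y(kD))$.

\medskip\noindent
\emph{Step 1: Lifting $\tau$.}
Let $\tau_j\in H^0(Y,\cF_j^q)$ be a lift of $\tau$. On $U_q$, each
local $q$-th root of $\tau$ lifts uniquely to a $q$-th root of $\tau_j$
in $\Omega^n_j$. This defines a map $\LL\to\Omega_j^n$, that is, a
section $\sigma_j$ of $\Omega_j^n\otimes\LL^{-1}$. Since $\tau$
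trivializes $\LL^{\otimes q}$, we have $\LL^{-1}=\MM_q$, and $\sigma_1$
corresponds to $\tau$ under \eqref{eq:roots}.

On an open cover of $U_q$ choose lifts $\tau_\alpha$ of $\tau_j$ modulo
$t^{j+1}$, and write $\tau_\beta=(1+t^jc_{\alpha\beta})\tau_\alpha$.
The obstruction of $\tau_j$ restricts on $U_q$ to the class of the
cocycle $(c_{\alpha\beta}\tau)$. The roots of $\tau_\alpha$ give local
lifts $\sigma_\alpha$ of $\sigma_j$, and
\[
 \sigma_\beta=\bigl(1+q^{-1}t^jc_{\alpha\beta}\bigr)\sigma_\alpha .
\]
Thus the restricted obstruction equals $q\,\delta(\sigma_j)$. It is
killed by $\theta$ by Lemma~\ref{lem:topological}, so the obstruction
vanishes by Lemma~\ref{lem:injective}. By induction we obtain
compatible lifts $\tau_j$ for all $j$.

\medskip\noindent
\emph{Step 2: Lifting in degree $m$.}
The roots of the $\tau_j$ give isomorphisms
$\cF^m_j|_{U_m}\simeq\Omega_j^n\otimes\MM_m$, by the formula in
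\eqref{eq:roots}; for $m=1$ no roots are needed. These isomorphisms
identify \eqref{eq:jets} on $U_m$ with the part of degree $n$ of
\eqref{eq:derham}. By Lemmas~\ref{lem:injective}
and~\ref{lem:topological}, the connecting map of \eqref{eq:jets} on
$H^0(Y,\cF^m_j)$ is zero. Hence every section $s$ of $\OO_Y(mD)$ lifts
to a section $s_j$ of $\cF^m_j$ for every $j$.

\medskip\noindent
\emph{Step 3: Convergence.}
By Grauert's coherence theorem, the stalk $M$ at $0$ of the first
direct image of $\cF^m$ is a finite $\CC\{t\}$-module. Let
$\partial_j\colon H^0(Y,\cF^m_j)\to M$ be the connecting map for
multiplication by $t^j$ on $\cF^m$. Then
$\partial_1(s)=t^{j-1}\partial_j(s_j)$ for every $j$. By Krull's
intersection theorem $\partial_1(s)=0$, and so $s$ extends.
\end{proof}

\section{Relative models}
\label{sec:relative}

We now show that, under condition \eqref{eq:star}, steps of the MMP on
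the central fiber extend to the family.

Let $(V,B)$ be a compact pair with $D=K_V+B$ $\Q$-Cartier. By a
\emph{step} we mean a diagram
\[
 V\xrightarrow{\ f\ }Z\xleftarrow{\ f^+\ }V^+
\]
of projective bimeromorphic morphisms of normal compact spaces, such
that $-D$ is $f$-ample, $f^+$ contracts no divisor, and
$D^+=K_{V^+}+B^+$ is $\Q$-Cartier and $f^+$-ample. Here $B^+$ is the
strict transform of $B$, and $f^+$ may be an isomorphism. A step is
determined by $f$, since $V^+$ is the relative $\Proj$ of the log
canonical algebra of $(Z,f_*B)$. We call the step \emph{extremal} if
all curves contracted by $f$ are numerically proportional. Flips and
divisorial contractions are extremal steps.

We use the following form of finite generation
\cite[Theorem~1.8]{Fuj}, \cite{DHP}. Let $h\colon\V\to\cZ$ be a
projective bimeromorphic morphism of normal spaces, and let $(\V,\cC)$
be klt. Then the relative log canonical algebra is locally finitely
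generated. Its $\Proj$ is a normal space $h^+\colon\V^+\to\cZ$, the map
$\V\dashrightarrow\V^+$ extracts no divisor, and $K_{\V^+}+\cC^+$ is
$h^+$-ample. On a common resolution, with projections $\alpha$ and
$\beta$, we have
\begin{equation}\label{eq:model}
 \alpha^*(K_\V+\cC)=\beta^*(K_{\V^+}+\cC^+)+E,
\end{equation}
where $E$ is effective and $\beta$-exceptional, and $\Supp E$ is the
relative stable base locus of the left side.

If $-(K_\V+\cC)$ is $h$-ample, then $\Exc h$ is covered by contracted
curves of negative degree. Hence
\begin{equation}\label{eq:support}
 \alpha^{-1}(\Exc h)\subset\Supp E .
\end{equation}
In this case $h^+$ contracts no divisor, since such a divisor would lie
in $\Exc h$ and so be a component of $E$. In particular, for a compact
klt pair, every projective bimeromorphic $f$ onto a normal space with
$-D$ relatively ample belongs to a step.

\subsection{Extension of one step}

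\begin{proposition}\label{prop:step}
Let $\cC$ be a klt boundary on a family $\V$. Let $f\colon V\to Z$ be a
projective bimeromorphic morphism onto a normal space, with $-(K_V+C)$
$f$-ample. Assume that $a(F;V,C)\ge0$ for every prime divisor $F$ over
$V$ whose center lies in $\Exc f$. Then there are a family $\V^+$ and a
bimeromorphic map $\phi\colon\V\dashrightarrow\V^+$ over $\Delta$,
extracting no divisor, with the following properties.
\begin{enumerate}
\item The map $\phi$ is an isomorphism near $V\setminus\Exc f$, the
divisor $\cC^+=\phi_*\cC$ is a klt boundary, and the central fiber
$(V^+,C^+)$ is the result of the step defined by $f$.
\item Let $\cB$ be a boundary on $\V$ such that $K_V+B$ is numerically
equivalent over $Z$ to $c(K_V+C)$, for a rational number $c>0$. Then
$\cB^+=\phi_*\cB$ is a boundary, and $(V^+,B^+)$ is the result of the
step for $(V,B)$ defined by $f$. If $m\cB$ is integral, every section
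of $m(K_{\V^+}+\cB^+)$ pulls back to a section of $m(K_\V+\cB)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: The contraction.}
We have $f_*\OO_V=\OO_Z$, and $R^1f_*\OO_V=0$ by the Kawamata--Viehweg
theorem. By \cite[Proposition~11.4]{KM92}, these two equalities imply
that $f$ extends to a morphism $h\colon\V\to\cZ$ over $\Delta$, where
$\cZ$ is a proper flat deformation of $Z$. The space $\cZ$ is normal
because $Z$ is. By flatness and properness, $h$ is an isomorphism over
a neighborhood of $Z^\circ=Z\setminus f(\Exc f)$. Thus $h$ is
bimeromorphic. Ampleness on fibers is an open condition, so
$-(K_\V+\cC)$ is $h$-ample after shrinking $\Delta$. Hence $h$ is
projective and $R^1h_*\OO_\V=0$.

Let $h^+\colon\V^+\to\cZ$ be the relative log canonical model of
$(\V,\cC)$, and use the notation of \eqref{eq:model}. The map $\phi$ is
an isomorphism over a neighborhood of $Z^\circ$.

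\medskip\noindent
\emph{Step 2: The central fiber.}
Since $\phi$ extracts no divisor, the divisor of $t$ on $\V^+$ is the
strict transform $V^+$ of $V$. Add the divisor of $t$ to both sides of
\eqref{eq:model}. As $E\ge0$, we see that $(\V^+,V^++\cC^+)$ is plt.
Therefore $V^+$ is normal, $\V^+$ is a family, and $\cC^+$ is a klt
boundary.

Suppose that $f^+=h^+|_{V^+}$ contracts a prime divisor $F$. Then $F$
lies over $Z\setminus Z^\circ$, so its center on $V$ lies in $\Exc f$.
We may assume that the strict transform $\widetilde V$ of $V$ on the
common resolution is smooth. It is not a component of $E$. By
\eqref{eq:support}, $F$ is a component of $E|_{\widetilde V}$.
Restricting \eqref{eq:model} to $\widetilde V$ gives
\[
 a(F;V,C)=a(F;V^+,C^+)-\mult_F\bigl(E|_{\widetilde V}\bigr)<0,
\]
because $F$ lies on $V^+$ and $C^+$ is effective. This contradicts the
hypothesis.

Thus $f^+$ contracts no divisor, and the complement of
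$(f^+)^{-1}(Z^\circ)$ has codimension at least two in $V^+$. It follows
that $C^+$ is the strict transform of $C$. Since $K_{V^+}+C^+$ is
$f^+$-ample, this proves (1).

\medskip\noindent
\emph{Step 3: The second boundary.}
Let $L$ be a Cartier multiple of $(K_\V+\cB)-c(K_\V+\cC)$. For
$z\in Z$, the bundle $L$ is numerically trivial on the projective space
$h^{-1}(z)$. Hence a power of $L$ has vanishing Chern class in
\[
 H^2(h^{-1}(z),\mathbb Z)=(R^2h_*\mathbb Z)_z .
\]
Since $R^1h_*\OO_\V=0$, the exponential sequence shows that this power
is trivial over a neighborhood of $z$. By the compactness of $Z$, one
power of $L$ is trivial locally over $\cZ$, after shrinking $\Delta$.

Since $\phi$ extracts no divisor, the same local trivializations show
that
\[
 K_{\V^+}+\cB^+\sim_\Q c(K_{\V^+}+\cC^+)\quad\text{locally over }\cZ .
\]
Hence $K_{\V^+}+\cB^+$ is $\Q$-Cartier and $h^+$-ample, and
\begin{equation}\label{eq:second}
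 \alpha^*(K_\V+\cB)=\beta^*(K_{\V^+}+\cB^+)+cE .
\end{equation}
As in Step~2, $B^+$ is the strict transform of $B$, so we obtain the
step for $(V,B)$.

Finally, take a section of $m(K_{\V^+}+\cB^+)$. Pull back its divisor
by $\beta$, add $mcE$, and push forward by $\alpha$. The result is
effective. By \eqref{eq:second}, it is the divisor of the same form
regarded as a section of $m(K_\V+\cB)$.
\end{proof}

\subsection{Extension of a sequence of steps}

\begin{proposition}\label{prop:sequence}
Let $\cB$ be a boundary on a family $\X$, with central fiber $(X,B)$
satisfying \eqref{eq:star} and $\SB(D)\ne X$. Let
\[
 (X,B)=(V_0,B_0)\dashrightarrow\cdots\dashrightarrow(V_l,B_l)=(Y,B_Y)
\]
be a finite sequence of steps. Assume one of the following:
\begin{enumerate}
\item[(a)] $(X,B)$ is klt;
\item[(b)] $(\X,\cB)$ is smooth and relative SNC with coefficients at
most one, every step is extremal, and every $B_i$ is $\Q$-Cartier.
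\end{enumerate}
Then $(Y,B_Y)$ is the central fiber of a family $\Y$ with boundary
$\cB_Y$, the strict transform of $\cB$, and $\Y$ carries a klt
boundary. If $m\cB$ is integral and every section of $\OO_Y(mD_Y)$
extends to $\Y$, then every section of $\OO_X(mD)$ extends to $\X$.
\end{proposition}

\begin{proof}
\emph{Step 1: The steps avoid $X\setminus\SB(D)$.}
Let $f_i\colon V_i\to Z_i$ be the contractions, and put
$X^\circ=X\setminus\SB(D)$. We claim that $X^\circ$ embeds as an open
subset of $V_i\setminus\Exc f_i$ for each $i$. Assume that it embeds in
$V_i$. The map $X\dashrightarrow V_i$ extracts no divisor, so sections
of multiples of $D$ are sections of the same multiples of $D_i$. They
have no common zero on $X^\circ$. On the other hand they all vanish on
$\Exc f_i$, which is covered by $D_i$-negative curves. Hence $X^\circ$
is disjoint from $\Exc f_i$, and it embeds in $V_{i+1}$.

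Let $F$ have center in $\Exc f_i$. By the claim, its center on $X$ lies
in $\SB(D)$. Discrepancies do not decrease in a step
\cite[Lemma~3.38]{KM98}. Hence \eqref{eq:star} gives
\begin{equation}\label{eq:nonnegative}
 a(F;V_i,B_i)\ge a(F;X,B)\ge0 .
\end{equation}

\medskip\noindent
\emph{Step 2: The family $\Y$.}
In case (a) put $\cC=\cB$. In case (b) put $\cC=(1-\eta)\cB$, where
$\eta>0$ is rational and so small that $-(K_{V_i}+(1-\eta)B_i)$ is
$f_i$-ample for every $i$. In both cases $\cC$ is a klt boundary. Write
$C_i$ for the transform of $C$ on $V_i$. In case (b), extremality shows
that $D_i$ is numerically equivalent over $Z_i$ to a positive rational
multiple of $K_{V_i}+C_i$. Since $C_i\le B_i$, inequality
\eqref{eq:nonnegative} holds also for $(V_i,C_i)$. We may therefore
apply Proposition~\ref{prop:step} successively to $f_0,\dots,f_{l-1}$.
This gives $\Y$ and a map $\X\dashrightarrow\Y$ which is an isomorphism
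near $X^\circ$.

\medskip\noindent
\emph{Step 3: Sections.}
A section $s$ of $\OO_X(mD)$ defines a section of $\OO_Y(mD_Y)$. Extend
it to $\Y$. By Proposition~\ref{prop:step}(2), the extension pulls back
to a section of $\OO_\X(m\cD)$. Its restriction to $X$ equals $s$ on
the dense open set $X^\circ$, and hence everywhere.
\end{proof}

\section{Models of the central fiber}
\label{sec:central}

In this section we find a sequence of steps after which
Theorem~\ref{thm:criterion} applies. Only here is the K\"ahler
hypothesis essential.

\subsection{Results from the K\"ahler minimal model program}
\label{sec:inputs}

Classes are real Bott--Chern $(1,1)$-classes. For a pseudoeffective
class $\alpha$ on a compact K\"ahler manifold, $N(\alpha)$ denotes the
negative part of its divisorial Zariski decomposition \cite{Bou}. Its
coefficients are lower semicontinuous on the pseudoeffective cone. If
$\alpha$ is big, they are the least generic Lelong numbers of the
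positive currents in $\alpha$. Thus, for a modification $\pi$ and a big
class $\alpha$,
\begin{equation}\label{eq:Npullback}
 N(\pi^*\alpha)\ge\pi^*N(\alpha),\qquad \pi_*N(\pi^*\alpha)=N(\alpha).
\end{equation}
If $\nu$ is a resolution of a normal compact K\"ahler space, $\alpha$
is nef, and $E$ is effective and $\nu$-exceptional, then
\cite[Lemma~A.5]{DHY}
\begin{equation}\label{eq:Nexceptional}
 N(\nu^*\alpha+E)=E .
\end{equation}

Let $(X,B)$ be a pair on a normal compact K\"ahler space, with $B$
rational, and put $D=K_X+B$. We use the following four results.

\begin{enumerate}
\item[(A)] If $(X,B)$ is log canonical and $D$ is pseudoeffective,
there is a projective log resolution $\mu\colon W\to X$ such that
$\mu^*D\sim_\Q P+N(\mu^*D)$, with $P$ semiample and $N(\mu^*D)$
rational. See \cite[Theorem~2.13]{OAI}, and
\cite[Proposition~3.2]{HL2} for this form.

\item[(B)] If $X$ is smooth, $B$ is SNC with coefficients at most one,
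and $D$ is pseudoeffective, there is a finite sequence of extremal
steps, through $\Q$-factorial compact K\"ahler dlt pairs, which ends
with $D_Y$ semiample. See \cite[Theorem~1.3]{HL2}, which uses (A), and
\cite{HW} for the klt case.

\item[(C)] If $(X,B)$ is klt, $\kappa$ is a K\"ahler class and
$D+\kappa$ is nef, then $D+\kappa=f^*\gamma$. Here $f$ is a projective
contraction onto a normal compact K\"ahler space, $\gamma$ is K\"ahler,
and $-D$ is $f$-ample \cite[Theorem~1.4]{HX}.

\item[(D)] If $(X,B)$ is klt, there is a small projective modification
$\widetilde X\to X$ with $\widetilde X$ strongly $\Q$-factorial
\cite[Theorems~2.27--2.28 and Corollary~2.29]{HX}. Let $\widetilde D$
be the pullback of $D$. Let $\beta$ be nef and big on $\widetilde X$,
and let $\xi$ be a modified K\"ahler class with
$\widetilde D+\beta+\xi$ nef. Then the $(\widetilde D+\beta)$-MMP with
scaling of $\xi$ can be run so that it terminates
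\cite[Theorem~1.5]{HX}.
\end{enumerate}

\subsection{Ample models without \texorpdfstring{$\Q$}{Q}-factoriality}

\begin{lemma}\label{lem:scaling}
Let $(X,B)$ be a compact K\"ahler klt pair such that some multiple of
$D$ is effective. Let $\omega$ be a K\"ahler class and $\varepsilon>0$.
Then there is a finite sequence of steps from $(X,B)$ to a compact
K\"ahler pair $(Y,B_Y)$ such that, on a sufficiently high common
resolution $X\xleftarrow{\mu}W\xrightarrow{\nu}Y$,
\begin{equation}\label{eq:approximate}
 \mu^*D-\nu^*D_Y\ge N\bigl(\mu^*(D+\varepsilon\omega)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Construction.}
Choose $\lambda_0>\varepsilon$ with $D+\lambda_0\omega$ K\"ahler, and
put $V_0=X$ and $\omega_0=\omega$. Suppose that we have a klt pair
$(V_i,B_i)$, a class $\omega_i$ and a number $\lambda_i>\varepsilon$,
such that $D_i+\lambda\omega_i$ is K\"ahler for all $\lambda<\lambda_i$
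close to $\lambda_i$. Let $\lambda_{i+1}<\lambda_i$ be the least
$\lambda\ge0$ for which $D_i+\lambda\omega_i$ is nef. If
$\lambda_{i+1}\le\varepsilon$, we stop.

Otherwise $\alpha=D_i+\lambda_{i+1}\omega_i$ is nef and not K\"ahler.
Take $\lambda\in(\lambda_{i+1},\lambda_i)$ and put
$u=\lambda_{i+1}/\lambda$. Then
\[
 \alpha=(1-u)(D_i+\kappa),\qquad
 \kappa=\frac{u}{1-u}(D_i+\lambda\omega_i),
\]
and $\kappa$ is K\"ahler. By (C), $\alpha=f_i^*\gamma$ with $\gamma$
K\"ahler and $-D_i$ $f_i$-ample. The map $f_i$ is bimeromorphic because
a multiple of $D_i$ is effective. It is not an isomorphism because
$\alpha$ is not K\"ahler.

Let $V_{i+1}$ be the result of the step defined by $f_i$, and define
$\omega_{i+1}$ by
\[
 D_{i+1}+\lambda_{i+1}\omega_{i+1}=(f_i^+)^*\gamma .
\]
For $\lambda<\lambda_{i+1}$ close to $\lambda_{i+1}$, the class
\[
 D_{i+1}+\lambda\omega_{i+1}
 =\frac{\lambda}{\lambda_{i+1}}(f_i^+)^*\gamma
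  +\Bigl(1-\frac{\lambda}{\lambda_{i+1}}\Bigr)D_{i+1}
\]
is K\"ahler, since $D_{i+1}$ is $f_i^+$-ample. Hence the construction
continues.

\medskip\noindent
\emph{Step 2: Negative parts.}
On a common resolution of $V_0,\dots,V_i$, let $E_j$ be the pullback of
$D_j$ minus the pullback of $D_{j+1}$. For $j<i$ this divisor is
effective and exceptional over $V_i$, and it is nonzero by
\eqref{eq:support}. The pullbacks of $D_j+\lambda\omega_j$ and
$D_{j+1}+\lambda\omega_{j+1}$ differ by $E_j$ at $\lambda=0$ and agree
at $\lambda=\lambda_{j+1}$. They therefore differ by
$(1-\lambda/\lambda_{j+1})E_j$ for every $\lambda$. By
\eqref{eq:Nexceptional}, for $\lambda_{i+1}\le\lambda\le\lambda_0$ we
obtain
\begin{equation}\label{eq:breaks}
 N\bigl(\mu^*(D+\lambda\omega)\bigr)
 =\sum_{j<i}\max\Bigl\{0,1-\frac{\lambda}{\lambda_{j+1}}\Bigr\}E_j .
\end{equation}
If the construction stops at $V_i$, then \eqref{eq:approximate} follows
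by taking $\lambda=\varepsilon$.

\medskip\noindent
\emph{Step 3: Finiteness.}
For a prime divisor $F$ over $X$ and $\lambda>0$, let $n_F(\lambda)$ be
the coefficient of $F$ in the left side of \eqref{eq:breaks}. By
\eqref{eq:Npullback}, it does not depend on the resolution on which $F$
appears. If $F$ is a component of $E_j$, then \eqref{eq:breaks} shows
that $n_F$ is not affine near $\lambda_{j+1}$.

Let $\widetilde X\to X$ be as in (D), and let $\widetilde\omega$ be the
pullback of $\omega$. It is nef and big. It is also modified K\"ahler.
Indeed, on a suitable resolution of $X$ dominating $\widetilde X$, the
pullback of $\omega$ minus a small exceptional divisor is K\"ahler, and
that divisor is exceptional over $\widetilde X$.

Apply (D) with $\beta=\varepsilon\widetilde\omega$ and
$\xi=(\lambda_0-\varepsilon)\widetilde\omega$. The scaling numbers of
this finite MMP divide $[\varepsilon,\lambda_0]$ into finitely many
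intervals. On each interval there is one model on which the transform
of $\widetilde D+\lambda\widetilde\omega$ is nef. The difference of the
pullbacks is an effective divisor, exceptional over that model, which
depends affinely on $\lambda$. By \eqref{eq:Nexceptional}, every $n_F$
is affine on each interval. Hence only finitely many of the numbers
$\lambda_j$ exceed $\varepsilon$, and the construction stops.
\end{proof}

\subsection{A log canonical pluricanonical divisor}

\begin{proposition}\label{prop:central}
Let $(X,B)$ be a compact K\"ahler pair with $mB$ integral and
$H^0(X,mD)\ne0$. Assume that either
\begin{enumerate}
\item[(a)] $(X,B)$ is klt, or
\item[(b)] $X$ is smooth and $B$ is SNC with coefficients at most one.
\end{enumerate}
Then there are a finite sequence of steps from $(X,B)$ to a compact
K\"ahler pair $(Y,B_Y)$, a multiple $q\ge2$ of $m$, and a nonzero
section $\tau$ of $\OO_Y(qD_Y)$, such that
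$\bigl(Y,B_Y+\frac{q-1}{q}\Div(\tau)\bigr)$ is log canonical. In case
\textup{(b)} the steps are extremal and the models are $\Q$-factorial.
\end{proposition}

\begin{proof}
In case (b) take the sequence given by (B). Choose $q$ such that $qD_Y$
is Cartier and free, and let $\tau$ be general. By Bertini's theorem on
a log resolution, $(Y,B_Y+\Div(\tau))$ is log canonical.

In case (a) let $\mu\colon W\to X$ and $P$ be as in (A). Put
$N=N(\mu^*D)$ and write $K_W+B_W=\mu^*D$. Choose a multiple $q\ge2$ of
$m$ such that $qD$ is Cartier, $qN$ is integral, $qP$ is free and
$q\mu^*D\sim qP+qN$. A general member $G\in|qP|$ is smooth and
transverse to the strata of $\Supp B_W$. There is a section $\tau$ of
$qD$ with $\mu^*\Div(\tau)=qN+G$.

Fix a K\"ahler class $\omega$ on $X$. By lower semicontinuity, there is
an $\varepsilon>0$ with
\[
 N\bigl(\mu^*(D+\varepsilon\omega)\bigr)\ge\frac{q-1}{q}N .
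\]
Let $(Y,B_Y)$ be given by Lemma~\ref{lem:scaling} for this
$\varepsilon$. Choose a common resolution
$W\xleftarrow{\pi}W'\xrightarrow{\nu}Y$ and put
$E=\pi^*\mu^*D-\nu^*D_Y$. By \eqref{eq:approximate} and
\eqref{eq:Npullback}, we have $qE\ge(q-1)\pi^*N$.

The form $\tau$ is also a section of $\OO_Y(qD_Y)$. Its divisor $H_Y$
on $Y$ satisfies $\nu^*H_Y=\pi^*(qN+G)-qE$. Therefore
\[
 \nu^*\Bigl(D_Y+\frac{q-1}{q}H_Y\Bigr)
 =\pi^*\Bigl(K_W+B_W+\frac{q-1}{q}G\Bigr)
  -\bigl(qE-(q-1)\pi^*N\bigr).
\]
The divisor $B_W+\frac{q-1}{q}G$ is SNC with coefficients less than
one, and the last bracket is effective. Hence all discrepancies of
$(Y,B_Y+\frac{q-1}{q}H_Y)$ are greater than $-1$.
\end{proof}

\section{Proof of the extension theorems}
\label{sec:proof}

We first combine the three preceding sections. We then reduce
Theorem~\ref{thm:main} to the case in which \eqref{eq:star} holds.

\begin{theorem}\label{thm:combined}
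Let $\cB$ be a boundary on a family $\X$ whose central fiber $(X,B)$ is
K\"ahler and satisfies \eqref{eq:star}. Assume that $(X,B)$ is klt, or
that $(\X,\cB)$ is smooth and relative SNC with coefficients at most
one. If $m\cB$ is integral, every section of $\OO_X(mD)$ extends.
\end{theorem}

\begin{proof}
We may assume that $H^0(X,mD)\ne0$. Take the steps, the integer $q$ and
the section $\tau$ given by Proposition~\ref{prop:central}. By
Proposition~\ref{prop:sequence}, their end product is the central fiber
of a family $(\Y,\cB_Y)$ which carries a klt boundary. Thus
\eqref{eq:restriction} holds on $\Y$ in degrees $m$ and $q$. By
Theorem~\ref{thm:criterion}, every section of $\OO_Y(mD_Y)$ extends.
The last assertion of Proposition~\ref{prop:sequence} completes the
proof.
\end{proof}

The klt case of Theorem~\ref{thm:combined} is
Theorem~\ref{thm:singular}.

\subsection{Moving a section off the strata}

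Removing the fixed part of the boundary is a standard device
\cite{HMX,LW,HL1}. When the boundary has reduced components, we must
remove it along all strata, and not only along divisors. Step~1 of the
next proof is Goward's algorithm \cite{Gow}.

\begin{lemma}\label{lem:newton}
Let $\Sigma$ be a reduced SNC divisor on a connected compact complex
manifold $X$, and let $s$ be a nonzero section of a line bundle. Then
there is a finite composition $\rho\colon X'\to X$ of blowups of
intersections of two boundary divisors with the following property. If
$\Sigma'=\sum_iD_i'$ is the reduced preimage of $\Sigma$, then
\[
 \Div(\rho^*s)=G+\sum_ie_iD'_i,
\]
where $e_i\ge0$, and $G$ is effective and contains no stratum of
$\Sigma'$.
\end{lemma}

\begin{proof}
\emph{Step 1: Separating signs.}
Let $\Gamma=\sum g_iD_i$ be an integral divisor supported on $\Sigma$.
In this step the $D_i$ are smooth but may be disconnected. We show that
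after such blowups the positive and negative parts of the pullback of
$\Gamma$ are disjoint.

Call $\{i,j\}$ bad if $D_i\cap D_j\ne\emptyset$ and $g_ig_j<0$. Give it
the weight
\[
 \bigl(\max\{|g_i|,|g_j|\},\ \min\{|g_i|,|g_j|\}\bigr),
\]
and order the weights lexicographically. Blow up $D_i\cap D_j$ for a
bad pair of maximal weight. This pair is no longer bad, and the
exceptional divisor has coefficient $g=g_i+g_j$.

Suppose that the exceptional divisor forms a bad pair with $D_k$. We
may assume that $g$ has the sign of $g_i$, so that $|g|<|g_i|$. Then
$\{i,k\}$ was bad, and its weight was larger than that of the new pair.
Thus the number of bad pairs of maximal weight drops, and the process
terminates. The disjointness persists under further blowups, so we can
achieve it for finitely many divisors $\Gamma$ at once.

\medskip\noindent
\emph{Step 2: Newton polyhedra.}
Cover $X$ by finitely many polydisks with coordinates $(z,w)$ in which
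$\Sigma=\{z_1\cdots z_r=0\}$. In each of them expand
$s=\sum_\alpha c_\alpha(w)z^\alpha$. The set
$\{\alpha:c_\alpha\not\equiv0\}\subset\mathbb N^r$ has finitely many
minimal elements. Any two of them, $\alpha$ and $\alpha'$, define a
divisor $\sum_i(\alpha_i-\alpha'_i)D_i$ on $X$, where $D_i$ is the
component given by $z_i=0$. Apply Step~1 to all these divisors, for all
the polydisks.

Over each polydisk, $\rho$ is a toric modification in the variables
$z$. The preimage is therefore covered by charts $(u,w)$ in which the
$z_i$ are monomials in $u_1,\dots,u_r$ with a unimodular exponent
matrix. Each chart is a complete Reinhardt domain in $u$. Distinct
monomials in $z$ become distinct monomials in $u$.

All the hyperplanes $u_i=0$ meet at $u=0$. By Step~1, the minimal
monomials $z^\alpha$ are therefore totally ordered by divisibility in
this chart. Let $z^{\alpha}$ be the least of them. It strictly divides
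every other monomial occurring in $s$. Hence
\[
 \rho^*s=z^{\alpha}g(u,w),\qquad g(0,w)=c_\alpha(w)\not\equiv0,
\]
with $g$ holomorphic. In this chart every stratum of $\Sigma'$ is
connected and contains $\{u=0\}$. Thus $g$ vanishes identically on no
stratum, and $G$ is the divisor of $g$.
\end{proof}

\subsection{The log smooth case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the fibers are points there is nothing to prove. Put $X=X_0$ and
$\Sigma=\sum_i\cD_i|_X$. Let $s$ be a nonzero section of
$mK_X+\lfloor mB_0\rfloor$. Since $b_i\le1$, we may regard $s$ as a
section of $m(K_X+\Sigma)$.

\medskip\noindent
\emph{Step 1: A new boundary.}
Apply Lemma~\ref{lem:newton} to $s$. The centers are restrictions of
intersections of two boundary divisors on the total space, and these
intersections are smooth over $\Delta$. Hence $\rho$ extends to a
modification $\X'\to\X$, where $\X'$ is smooth over $\Delta$ and the
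reduced preimage $\sum_i\cD_i'$ of the boundary is relative SNC. Its
central fiber $X'$ is K\"ahler. Each prime component $\cD_i'$ is proper
and smooth over the disk, so its central fiber $D_i'$ is prime.

Since $\rho^*(K_X+\Sigma)=K_{X'}+\Sigma'$, the $m$-canonical form
$\rho^*s$ has order $e_i-m$ along $D_i'$. Put
\[
 b_i'=\max\{0,1-e_i/m\}\in[0,1],\qquad \cB'=\sum_ib'_i\cD_i' .
\]
Thus $mB'$ is the polar divisor of the form $\rho^*s$. If $\cD_i'$ is
the strict transform of $\cD_i$, then $mb_i'\le\lfloor mb_i\rfloor$.
Regarded as a section $s'$ of $m(K_{X'}+B')$, our form has divisor
\[
 \Div(s')=G+\sum_{e_i>m}(e_i-m)D_i' .
\]
This divisor contains no stratum of $\Supp B'$.

\medskip\noindent
\emph{Step 2: Condition \eqref{eq:star}.}
Let $F$ be a prime divisor over $X'$ whose center $T$ lies in
$\SB(K_{X'}+B')$. Then $T\subset\Supp\Div(s')$, so $T$ is not a stratum
of $\Supp B'$. Near a general point of $T$, choose coordinates such
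that $\Supp B'=\{z_1\cdots z_r=0\}$ and such that $z_1,\dots,z_{r+1}$
vanish on $T$. The pair $(X',B'+\{z_{r+1}=0\})$ is log canonical there.
Hence
\[
 a(F;X',B')\ge-1+\ord_F(z_{r+1})\ge0 .
\]

\medskip\noindent
\emph{Step 3: Extension and descent.}
By Theorem~\ref{thm:combined}, $s'$ extends to a relative $m$-canonical
form near $X'$ with poles bounded by $m\cB'$. The map $\X'\to\X$ is an
isomorphism outside a subset of $\X$ of codimension two. By Hartogs'
theorem and the inequalities $mb_i'\le\lfloor mb_i\rfloor$, this form
is a section of $mK_{\X/\Delta}+\lfloor m\cB\rfloor$ near $X$. It
restricts to $s$.

Finally, let $\cF=\OO_\X(mK_{\X/\Delta}+\lfloor m\cB\rfloor)$. The
sheaf $p_*\cF$ is coherent and torsion free, hence locally free on
$\Delta$. Its rank equals $P_m(X_t,B_t)$ for small $t\ne0$. Its fiber
at $0$ injects into $H^0(X,\cF|_X)$, and we have shown that this map is
onto. Hence the rank also equals $P_m(X_0,B_0)$.
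\end{proof}

Corollary~\ref{cor:open} follows by applying the theorem at every point
of the disk.

\subsection{Canonical singularities}

\begin{proof}[Proof of Corollary~\ref{cor:canonical}]
After shrinking the disk, $\X$ and all its fibers have canonical
singularities; see \cite{Kaw}, and \cite[Chapter~VI, Section~5]{Nak}
for analytic spaces. In particular, $K_\X$ is $\Q$-Cartier. By
\eqref{eq:restriction}, the sheaf $\OO_\X(mK_\X)$ restricts to
$\OO_{X_t}(mK_{X_t})$ on every fiber, and the latter has $P_m(X_t)$
independent sections. If $X_0$ is K\"ahler, Theorem~\ref{thm:singular}
applies with $\cB=0$. The last paragraph of the preceding proof then
gives the assertion.

In general let $g\colon X_0\to\overline X_0$ be the given morphism.
Both spaces have rational singularities, so
$g_*\OO_{X_0}=\OO_{\overline X_0}$ and $R^1g_*\OO_{X_0}=0$. As in
Step~1 of the proof of Proposition~\ref{prop:step}, $g$ extends to a
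morphism $\X\to\overline\X$ to a flat deformation of $\overline X_0$.
This morphism is an isomorphism over a neighborhood of a general point
of $\overline X_0$. Hence, for small $t$, the map
$X_t\to\overline X_t$ is a bimeromorphic morphism of irreducible spaces
with canonical singularities. Thus $P_m(X_t)=P_m(\overline X_t)$, and
the right side is constant by the first case.
\end{proof}

\section{Applications and examples}
\label{sec:applications}

We record the consequences for direct images, show that the range of
coefficients cannot be enlarged, and describe what the argument gives
in class $\mathscr C$.

\subsection{Direct images}

\begin{theorem}\label{thm:base}
Let $f\colon\X\to S$ be a proper holomorphic submersion onto a
connected complex manifold, with connected K\"ahler fibers. Let $\cB$
be a real divisor with coefficients in $[0,1]$ which is relative SNC
over $S$. Then, for every $m\ge1$, the sheaf
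\[
 \mathcal E_m=f_*\OO_\X\bigl(mK_{\X/S}+\lfloor m\cB\rfloor\bigr)
\]
is locally free and commutes with arbitrary base change. If $S$ is
Stein, every section on a fiber extends to $\X$. Moreover, if
$\mathcal R\le\lfloor\cB\rfloor$ is a reduced divisor, then the
restriction map from $H^0(X_s,mK_{X_s}+\lfloor mB_s\rfloor)$ to
sections on $R_s$ has rank independent of $s$.
\end{theorem}

\begin{proof}
Two points of a coordinate ball in $S$ lie on an affine disk in that
ball. Theorem~\ref{thm:main}, applied at each point of such a disk,
shows that $P_m(X_s,B_s)$ is constant. Grauert's theorem and the
analytic base change theorem \cite[Chapter~III]{BS} give local freeness
and base change. Over a Stein base, $\mathcal E_m$ is generated by its
global sections by Cartan's Theorem~A, which gives the global
extension. The kernel of the restriction map has dimension
$P_m(X_s,B_s-R_s/m)$, and this is constant by the first assertion.
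\end{proof}

\subsection{Coefficients greater than one}

\begin{example}\label{ex:sharp}
Let $C$ be an elliptic curve. Let $(L_t)_{t\in\Delta}$ be a nonconstant
holomorphic family of line bundles of degree zero on $C$, with $L_0$
trivial. Put $X_t=\mathbb P(\OO_C\oplus L_t)$. The two summands give
disjoint sections $S_t$ and $S'_t$, with normal bundles $L_t^{-1}$ and
$L_t$, and $K_{X_t}+S_t+S_t'\sim0$.

Fix $b>1$ and put $B_t=S_t+bS'_t$. Then
$mK_{X_t}+\lfloor mB_t\rfloor\sim kS'_t$, where
$k=\lfloor mb\rfloor-m$. Hence
\[
 P_m(X_t,B_t)=\sum_{j=0}^kh^0(C,L_t^{j}).
\]
This equals $k+1$ at $t=0$, and it equals $1$ for small $t\ne0$. So the
invariance fails as soon as $m(b-1)\ge1$.
\end{example}

\subsection{Central fibers in Fujiki's class}

The following consequence of Theorem~\ref{thm:criterion} uses no result
from Section~\ref{sec:inputs}.

\begin{corollary}\label{cor:semiample}
Let $\cB$ be a boundary on a family $\Y$. Suppose that $Y$ is in class
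$\mathscr C$, that $(Y,B)$ is log canonical, and that $K_Y+B$ is
semiample. Then $K_\Y+\cB$ is relatively semiample near $Y$. If $m\cB$
is integral and \eqref{eq:restriction} holds in degree $m$, then every
section of $\OO_Y(mD)$ extends.
\end{corollary}

\begin{proof}
Choose $q\ge2$ so divisible that $q\cB$ is integral, $q\cD$ is Cartier
and $qD$ is free; for the second assertion take also $q\ge m$. A
general section $\tau$ of $qD$ satisfies the hypothesis of
Theorem~\ref{thm:criterion}. Apply that theorem in degrees $q$ and $m$.
The extended sections of degree $q$ have no common zero on $Y$, hence
none near $Y$.
\end{proof}

\begin{remark}\label{rem:fujiki}
Sections~\ref{sec:criterion} and~\ref{sec:relative} apply to any
central fiber in class $\mathscr C$. What is missing for such a fiber
is the sequence of steps in Proposition~\ref{prop:central}, whose
construction uses a K\"ahler class. One can run the MMP on a K\"ahler
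modification, but that modification need not deform with the family.
Beyond the cases given by Corollary~\ref{cor:canonical},
Theorem~\ref{thm:criterion} and Proposition~\ref{prop:sequence}, we
leave the invariance of plurigenera in class $\mathscr C$ open.
\end{remark}

\end{document}
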